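\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{nota*}{Notation}
\newtheorem*{remark*}{Remark}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sec}{Sec}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tom}{\tilde\omega}

\title{Extensions of arbitrary free measure-preserving actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, if $\Gamma$ is hyperbolic relative to infinite subgroups $\Delta_1,\dots,\Delta_k$, then any free measure-preserving actions of the $\Delta_i$ are, up to conjugacy, the restrictions of one free action of $\Gamma$. For an infinite quasiconvex subgroup $\Delta$ of a hyperbolic group $\Gamma$, we deduce that every free action of $\Delta$ extends to a free action of $\Gamma$ on the same space if and only if $\Delta$ is almost malnormal. As an application, a nontrivial word map on $\Aut(X,\mu)$ is surjective exactly when the word is not a proper power.
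\end{abstract}
\maketitle

\section{Introduction}
Let $(X,\mu)$ be a standard atomless probability space and $G=\Aut(X,\mu)$. When $\Delta$ is a subgroup of a countable group $\Gamma$, co-induction shows that each measure-preserving action of $\Delta$ is a factor of the restriction of an action of $\Gamma$. Extending the action \emph{without enlarging the space} is much harder, since it amounts to solving a system of equations in $G$. It can already be impossible for $2\Z\le\Z$, because some aperiodic transformations have no square root.

For this reason, work on the extension problem has concentrated on generic actions. King \cite{Kin} proved that the generic transformation has roots of all orders. Melleray \cite{Mel}, generalizing a theorem of Ageev, proved that a generic action of a finitely generated subgroup of a countable abelian group extends to a free action of that group. Ageev \cite{Age} then settled all abelian pairs. Melleray also gave nonabelian counterexamples, and raised the problem of understanding for which pairs $\Delta\le\Gamma$ extension is possible; see also \cite[p.~75]{Kec}. The abelian extensions are found in the centralizer of the action. This centralizer is large generically, but can be as small as possible for a given action.

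We show that, in the presence of negative curvature, no genericity assumption is needed. Our main result is the following (Theorem~\ref{t:main} below).

\begin{theorem*}
Let $\Gamma$ be a countable group which is hyperbolic relative to infinite subgroups $\Delta_1,\dots,\Delta_k$, and let $\sigma_i$ be any free measure-preserving action of $\Delta_i$ on $(X,\mu)$. Then there is a free measure-preserving action of $\Gamma$ on $(X,\mu)$ whose restriction to $\Delta_i$ is conjugate to $\sigma_i$ for every $i$.
\end{theorem*}

For $k=1$ this says that every free action of $\Delta_1$ extends to a free action of $\Gamma$. The actions need not be ergodic, and the subgroups need not be amenable. We obtain the following consequences.
\begin{itemize}
\item An infinite quasiconvex subgroup $\Delta$ of a hyperbolic group $\Gamma$ has the property that all its free actions extend to free actions of $\Gamma$ if and only if it is almost malnormal (Corollary~\ref{c:hyp}). This covers, in particular, all nontrivial finitely generated subgroups of free groups of finite rank.
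\item In a torsion-free hyperbolic group, finitely many elements which generate pairwise nonconjugate maximal cyclic subgroups can be made to act as arbitrary aperiodic transformations, up to conjugacy. For instance, every aperiodic transformation is a product of two conjugates of any other one (Corollary~\ref{c:elements}).
\item If a nontrivial word $w$ is not a proper power, then the equation $w(x_1,\dots,x_n)=T$ has a solution in $G$ for every $T\in G$ (Corollary~\ref{c:words}).
\item Each infinite finitely generated group embeds in a Kazhdan group to which all its free actions extend (Corollary~\ref{c:T}).
\end{itemize}

To our knowledge the theorem is new even when $\Gamma$ is free and $\Delta_1$ is cyclic, apart from particular words. The case of the commutator is due to Ryzhikov \cite{Ryz}. The statement about words is the measure-theoretic counterpart of a theorem of Mycielski and Lyndon on infinite symmetric groups \cite{DM}; an approximate version for finite symmetric groups was proved by Schneider and Thom \cite{ST}. Extension theorems under similar geometric hypotheses are known for quasi-cocycles \cite{HO} and for isometric actions \cite{AHO}. In both cases the group which is being acted on, or the space, is allowed to grow.

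Our approach starts from the co-induced action, in which the cosets of the $\Delta_i$ carry independent copies of the $\sigma_i$. We modify it so that each coset determines more and more of what the others carry. At each step, the information that a coset must acquire can be simulated inside $\sigma_i$, with exactly the right statistics up to a large scale. This relies on an exact form of an idea of Ab\'ert and Weiss \cite{AW}. The simulation is wrong at larger scales, and we correct the measure accordingly by an infinite product of densities, one for each coset, much as in a Riesz product. Hyperbolicity ensures that this product defines an invariant probability measure. The use of projections between cosets is inspired by \cite{BBF}.

Section~2 contains a lemma on free actions and the geometry that we need. In Section~3 we prove the theorem, derive its consequences, and discuss what remains open.

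\section{Background and terminology}
\subsection{Free actions}
All actions on $(X,\mu)$ preserve $\mu$, and null sets are neglected. A \emph{partition} is a measurable map $a$ from $X$ to a finite set. Given an action of $\Delta$, the \emph{$a$-name} of $x$ is $(a(p^{-1}x))_{p\in\Delta}$. Its law is invariant under the left shift.

If the action is free and $F\subseteq\Delta$ is finite, there is a partition $\chi$ such that $\chi(\gamma x)\ne\chi(x)$ for all $\gamma\in F\setminus\{1\}$. Indeed, Borel graphs of bounded degree have finite Borel colourings \cite{KST}. We say that $\chi$ is an \emph{$F$-colouring}.

The next lemma is an exact version of the fact that a free action weakly contains its product with a Bernoulli shift \cite{AW,TD}.

\begin{lemma}\label{l:indep}
Let $\Delta$ act freely on $(X,\mu)$. Let $a$ be a partition, $F\subseteq\Delta$ a finite set, and $\lambda$ a probability measure on a finite set. There is a partition $u$ such that the random variables $u(p^{-1}x)$, $p\in F$, are independent, have law $\lambda$, and are jointly independent of $(a(p^{-1}x))_{p\in F}$.
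\end{lemma}

\begin{proof}
Take an $F^{-1}F$-colouring $\chi\colon X\to\{1,\dots,N\}$. We define $u$ on $C_t=\chi^{-1}(t)$ by induction on $t$. Let $u_t$ be equal to $u$ on $C_1\cup\dots\cup C_{t-1}$, and to a dummy symbol elsewhere. The maps $x\mapsto(a,\chi,u_t)(\gamma x)$, $\gamma\in F^{-1}F$, generate a finite algebra. Since $\mu$ is atomless, we can choose $u$ on $C_t$ with conditional law $\lambda$ on each atom of this algebra contained in $C_t$.

Consider an event which prescribes $a(p^{-1}x)$ and $\chi(p^{-1}x)$ for all $p\in F$, and $u(p^{-1}x)$ for $p$ in a nonempty subset $F'$. We may assume that the prescribed colours are distinct. Let $p\in F'$ have the largest colour, say $t$. In terms of the point $p^{-1}x$, the conditions other than the one on $u(p^{-1}x)$ define a union of atoms contained in $C_t$. So the condition on $u(p^{-1}x)$ multiplies the probability by the $\lambda$-measure of the prescribed value. We conclude by induction on $|F'|$.
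\end{proof}

\subsection{Relatively hyperbolic groups}
Let $\Gamma$ be hyperbolic relative to infinite subgroups $\Delta_1,\dots,\Delta_k$, and put $\cL=\bigsqcup_i\Gamma/\Delta_i$. We use the following description; see \cite{Bow}, and \cite{Hru} for its equivalence with the other definitions. The group $\Gamma$ acts properly by isometries on a proper geodesic hyperbolic space $(Y,d)$. It preserves a locally finite family of disjoint horoballs, equivariantly indexed by $\cL$. The action is cocompact on the complement of the horoballs, and $\Delta_i$ acts cocompactly on the boundary of its horoball.

A family $(\Delta_i)$ is \emph{almost malnormal} if $\Delta_i\cap g\Delta_jg^{-1}$ is finite unless $i=j$ and $g\in\Delta_i$. A hyperbolic group is hyperbolic relative to any finite almost malnormal family of infinite quasiconvex subgroups \cite[Theorem~7.11]{Bow}.

\begin{nota*}
The elements of $V=\Gamma\times\{1,\dots,k\}$ are called \emph{sites}, and $p_i=(1,i)$. We identify the coset $g\Delta_i\in\cL$ with $g\Delta_i\times\{i\}$, so that $\cL$ is a partition of $V$. For $\ell\in\cL$, let $H_\ell$ be the closed neighbourhood of the corresponding horoball, of a fixed radius large enough for these sets to cover $Y$. Fix $y_i\in H_{\Delta_i}$. The \emph{position} of the site $p=(g,i)$ is $\bar p=gy_i$, and we write $d(p,q)$ for $d(\bar p,\bar q)$.

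For $\cS\subseteq\cL$ put $V_\cS=\bigcup_{\ell\in\cS}\ell$ and $H_\cS=\bigcup_{\ell\in\cS}H_\ell$. For $A\subseteq Y$, let $A^r$ be its closed $r$-neighbourhood, and let $\pr_\ell(A)$ be the set of all nearest points in $H_\ell$ to points of $A$.
\end{nota*}

A bounded subset of $Y$ meets finitely many $H_\ell$ and contains the positions of finitely many sites. We fix a constant $c>0$ with the following properties.
\begin{enumerate}
\item[(G1)] Geodesic triangles are $c$-thin, and each $H_\ell$ is $c$-quasiconvex.
\item[(G2)] $\diam\pr_\ell(A)\le\diam A+c$ for all $A\subseteq Y$.
\item[(G3)] $\diam\pr_\ell(A)\le c$ if $A=H_m$ with $m\neq\ell$, if $A$ is a geodesic segment at distance greater than $c$ from $H_\ell$, or if $A$ is a closed ball $B(y,t)$ with $t\le d(y,H_\ell)$.
\item[(G4)] If $m\ne\ell$, each point of $\pr_\ell(H_m)$ is within $c$ of the position of a site of $\ell$.
\end{enumerate}
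These facts are standard. By quasiconvexity there is $C$ such that, whenever $x'\in\pr_\ell(x)$, $y'\in\pr_\ell(y)$ and $d(x',y')>C$, any geodesic $[x,y]$ passes within $C$ of both $x'$ and $y'$, and
\[
d(x,y)\ge d(x,x')+d(x',y')+d(y',y)-C .
\]
This gives (G2) and (G3), because neighbourhoods of a given radius of two disjoint horoballs have intersection of uniformly bounded diameter. Property (G4) holds because $\pr_\ell(H_m)$ stays close to the boundary of the horoball. A reader interested only in hyperbolic groups may take for $Y$ a Cayley graph and for $H_\ell$ the $1$-neighbourhood of the coset $\ell$.

Given $\ell\in\cL$ and $A\subseteq Y$, say that a coset $m\ne\ell$ \emph{lies over} $A$ if $\pr_\ell(H_m)$ meets $A$. The \emph{sector} $\Sec_\ell(A)\subseteq V$ consists of the sites of $\ell$ with position in $A$, and all the sites of the cosets lying over $A$. By (G2) and (G3),
\begin{equation}\label{e:sec}
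p\in\Sec_\ell(A)\ \text{ and }\ d(p,q)\le\rho\quad\Longrightarrow\quad q\in\Sec_\ell(A^{\rho+2c}).
\end{equation}

\begin{defn}
A finite nonempty set $\cS\subseteq\cL$ is \emph{$t$-tight} if $\diam\pr_m(H_\cS)\le t$ for all $m\notin\cS$. It is \emph{tight} if it is $15c$-tight. It is \emph{convex} if it is $7c$-tight and $H_\cS$ is $4c$-quasiconvex.
\end{defn}

Singletons are convex. Given $R\ge 6c$ and a finite set $E\subseteq V_\cS$, put
\[
\cS[E]=\cS\cup\{m\in\cL\colon H_m\text{ meets }B(\bar p,R)\text{ for some }p\in E\}.
\]
It is essential that the constants in the next lemma do not deteriorate.

\begin{lemma}\label{l:convex}
Let $R\ge6c$ and let $\cS$ be convex. Then $\cS[E]$ is convex for all sufficiently large finite $E\subseteq V_\cS$, and for all finite $E\subseteq V_\cS$ if $\cS$ is a singleton. In particular, every finite subset of $\cL$ is contained in a convex set.
\end{lemma}

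\begin{proof}
Choose a point in each $H_\ell$, $\ell\in\cS$, and join each pair of these points by a geodesic. Only finitely many $H_m$ come within $c$ of these geodesics. Such an $H_m$ is within $5c$ of $H_\cS$. If $m\notin\cS$, it is therefore within $6c$ of the position of a site of $V_\cS$, by (G4). So $\cS[E]$ contains all these cosets when $E$ is large. When $\cS$ is a singleton there are no geodesics, and no condition on $E$.

Any two points of $H_{\cS[E]}$ are joined by a chain of at most seven sets, consecutive ones intersecting. Each set is an $H_\ell$ with $\ell\in\cS[E]$, a ball $B(\bar p,R)$ with $p\in E$, or one of the chosen geodesics. If $m\notin\cS[E]$, then (G3) applies to each of them, so $\cS[E]$ is $7c$-tight.

The balls and the chosen geodesics are contained in $H_{\cS[E]}$, because the $H_m$ cover $Y$. The chain thus gives a path made of at most seven geodesic segments, all within $c$ of $H_{\cS[E]}$; each ball is crossed along one radius. A geodesic with the same endpoints stays within $3c$ of this path. Hence $H_{\cS[E]}$ is $4c$-quasiconvex.

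For the last assertion, take a singleton, a single site and a large $R$.
\end{proof}

\begin{lemma}\label{l:peel}
Let $\cU$ be tight and let $\cU'\supsetneq\cU$ be finite. There is $m\in\cU'\setminus\cU$ such that $\diam\pr_m(H_{\cU'\setminus\{m\}})\le18c$.
\end{lemma}

\begin{proof}
Fix $o\in H_\cU$ and choose $m\in\cU'\setminus\cU$ maximizing $d(o,H_m)$. The ball $B(o,d(o,H_m))$ meets $H_\cU$ and every $H_{m'}$ with $m'\in\cU'\setminus\cU$. Now apply (G3) and the tightness of $\cU$.
\end{proof}

\begin{lemma}\label{l:complete}
Let $\cS$ be convex, $\ell\in\cS$, and let $\cT_0$ be a finite set of cosets lying over $A$. There is a finite set $\cT\supseteq\cT_0$ of cosets lying over $A^{2c}$ such that $\cS\cup\cT$ is tight.
\end{lemma}

\begin{proof}
For each $m_0\in\cT_0$ choose a geodesic from a point $x\in H_{m_0}$ to a point $o\in\pr_\ell(x)\cap A$. Let $\cT$ consist of all $m\ne\ell$ such that $H_m$ comes within $c$ of one of these geodesics. Every point of such a geodesic has its endpoint $o$ as a nearest point in $H_\ell$. So the members of $\cT$ lie over $A^{2c}$, by (G2).

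If $m\notin\cS\cup\cT$, each geodesic has a projection of diameter at most $c$ to $H_m$. By (G2) and (G3), $\pr_m(H_\cT)$ is then within $4c$ of $\pr_m(H_\cS)$. Thus $\diam\pr_m(H_{\cS\cup\cT})\le 7c+8c$.
\end{proof}

\section{Proof of the main result}
We isolate a conditional independence property of invariant random labellings of $V$. A series of lemmas then shows that it survives each operation in one step of the construction.

\begin{nota*}
We fix free actions $\sigma_i$ of $\Delta_i$ on $(X,\mu)$. Given finite alphabets $\Omega_1,\dots,\Omega_k$, a \emph{labelling} $\omega$ assigns an element $\omega_p\in\Omega_i$ to each site $p=(g,i)$. We write $\omega_J$ for its restriction to $J\subseteq V$, and $\omega_\cS$ for $\omega_{V_\cS}$. A \emph{process} is a $\Gamma$-invariant probability measure on labellings. Its \emph{marginals} are the laws of the $\omega_{\Delta_i}$. It is \emph{adapted} to partitions $a=(a_1,\dots,a_k)$ if its $i$-th marginal is the law of the $a_i$-name under $\sigma_i$, for each $i$.
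\end{nota*}

\begin{defn}
A process is \emph{$r$-local} if the following holds for every convex $\cS$, every $\ell\in\cS$ and every $A\subseteq Y$. Whenever $\varphi$ is a bounded measurable function of the labels in $\Sec_\ell(A)$, the conditional expectation $\E[\varphi\mid\omega_\cS]$ depends only on the labels in $V_\cS\cap\Sec_\ell(A^r)$.
\end{defn}

When $r$ is given and $\cS$ is finite, the \emph{gate} of $m\in\cS$ in $\cS$ is the set of sites of $m$ whose position is within $r$ of $\pr_m(H_{\cS\setminus\{m\}})$. Gates are finite.

\begin{lemma}\label{l:gates}
Let $P$ be $r$-local, let $\cS\subseteq\cL$ be finite, and let $J\subseteq V_\cS$ contain all the gates in $\cS$.
\begin{enumerate}
\item[(i)] Given $\omega_J$, the $\omega_m$, $m\in\cS$, are independent, and the conditional law of $\omega_m$ is its law given $\omega_{J\cap m}$.
\item[(ii)] Assume that $\cS$ is convex, that $\ell\in\cS$, and that $J$ contains the sites of $\ell$ with position in $A^r$. If $\varphi$ is a bounded function of the labels in $\Sec_\ell(A)$, then $\E[\varphi\mid\omega_J]$ depends only on the labels in $J\cap\Sec_\ell(A^r)$.
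\end{enumerate}
\end{lemma}

\begin{proof}
Apply locality to the convex set $\{m\}$ and to $\pr_m(H_{\cS\setminus\{m\}})$. It shows that the law of $\omega_{\cS\setminus\{m\}}$ given $\omega_m$ depends only on the labels in the gate of $m$. So $\omega_m$ and $\omega_{\cS\setminus\{m\}}$ are independent given $\omega_{J\cap m}$. As this holds for each $m$, we get (i).

For (ii), note that $\E[\varphi\mid\omega_\cS]$ is a function of the labels of $\ell$ with position in $A^r$, and of the $\omega_m$ for $m\in\cS$ lying over $A^r$. Condition on $\omega_J$ and use (i).
\end{proof}

The first operation is refinement of the partitions.

\begin{lemma}\label{l:refine}
Let $P$ be $r$-local and adapted to $a$, and let $b_i$ refine $a_i$ for each $i$. There is an $r$-local process $P^*$, adapted to $b$, whose $a$-labels have law $P$. Moreover, given $g\in\Gamma\setminus\Delta_1$ and $\varepsilon>0$, we have $P^*(\omega_{p_1}=\omega_{gp_1})<\varepsilon$ as soon as the atoms of $b_1$ have small enough measure.
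\end{lemma}

\begin{proof}
Sample the $a$-labels according to $P$. Then, independently on each coset, sample the $b$-name from its conditional law given the $a$-name. This defines $P^*$.

To check locality, start from a function of the $b$-labels in $\Sec_\ell(A)$, and integrate out the second sampling on the cosets outside $\cS$. We obtain a function of $b$-labels in $V_\cS\cap\Sec_\ell(A)$ and of the $a$-labels on the cosets outside $\cS$ lying over $A$. The law of the latter given the $b$-labels on $V_\cS$ is their law given the $a$-labels on $V_\cS$. So the locality of $P$ applies.

By Lemma~\ref{l:gates}(i), the $P$-law of $(\omega_{\Delta_1},\omega_{g\Delta_1})$ has a density with respect to the product of its two marginals, and this density depends on finitely many labels. It is therefore bounded, say by $M$. The corresponding $P^*$-law has the same density. Hence $P^*(\omega_{p_1}=\omega_{gp_1})$ is at most $M$ times the largest measure of an atom of $b_1$.
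\end{proof}

In the second operation, each site records labels of the nearby cosets. Let $P$ be $r$-local and $R\ge6c$. Put $\rho=2R+9c+r$, and for $p\in V$ let
\[
D_p=\{q\in V\colon d(p,q)\le\rho,\text{ and } q\in m \text{ for some } m\in\cL\text{ such that }H_m\text{ meets }B(\bar p,R)\}.
\]
This finite set contains every site within $R$ of $p$, and $D_{gp}=gD_p$. So $\tom_p=\omega_{D_p}$ defines a labelling by finite alphabets. Its law $\tilde P$ is a process.

\begin{lemma}\label{l:block}
Let $s=2\rho+4c+r$.
\begin{enumerate}
\item[(i)] The process $\tilde P$ is $s$-local.
\item[(ii)] Let $p\in\ell\in\cL$ and let $E\subseteq\ell$ be finite. The law of $\tom_p$ given $\omega_\ell$ and $\tom_E$ depends only on the labels $\omega_q$, $q\in\ell$, and $\tom_q$, $q\in E$, for which $d(p,q)\le s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cS$ be convex, $\ell\in\cS$, and let $E\subseteq V_\cS$ be a finite set such that $\cS[E]$ is convex. Put
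\[
J=V_\cS\cup\bigcup_{q\in E}D_q\subseteq V_{\cS[E]} .
\]
Knowing $\omega_J$ is the same as knowing $\omega_\cS$ and $\tom_E$.

We claim that $J$ contains all the gates in $\cS[E]$. This is clear for the members of $\cS$. Let $m\in\cS[E]\setminus\cS$, and choose $q\in E$ such that $H_m$ meets $B(\bar q,R)$. As $\cS$ is $7c$-tight, $\pr_m(H_\cS)\subseteq B(\bar q,R+7c)$. For every other $m'\in\cS[E]$, the set $H_{m'}$ comes within $R$ of $H_\cS$. By (G2) and (G3), it follows that $\pr_m(H_{m'})\subseteq B(\bar q,2R+9c)$. So the gate of $m$ is contained in $D_q$, proving the claim.

Let $\beta=\rho+2c$, so that $s=2\beta+r$. Let $\varphi$ be a bounded function of the restriction of $\tom$ to $\Sec_\ell(A)$. By \eqref{e:sec}, it is a function of the restriction of $\omega$ to $\Sec_\ell(A^\beta)$. By Lemma~\ref{l:gates}(ii), $\E[\varphi\mid\omega_J]$ depends only on the labels in $J\cap\Sec_\ell(A^{\beta+r})$. A site of this set either lies in $V_\cS$, or lies in $D_q$ for some $q\in E$; in the second case $q\in\Sec_\ell(A^s)$, by \eqref{e:sec}. Therefore
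\begin{equation}\label{e:block}
\E[\varphi\mid\omega_\cS,\tom_E]\ \text{ depends only on }\ \omega_{V_\cS\cap\Sec_\ell(A^s)}\ \text{ and }\ \tom_{E\cap\Sec_\ell(A^s)} .
\end{equation}
By Lemma~\ref{l:convex}, we may let $E$ increase to $V_\cS$ in \eqref{e:block}. Martingale convergence then gives (i). The same lemma allows us to take $\cS=\{\ell\}$ and any finite $E\subseteq\ell$. With $A=\{\bar p\}$, this gives (ii).
\end{proof}

The marginals of $\tilde P$ involve randomness coming from other cosets. The third operation imitates this randomness inside the $\sigma_i$. Let $\nu$ and $\nu'$ be $\Delta_i$-invariant laws on the labellings of $\Delta_i$. Say that $\nu'$ \emph{imitates $\nu$ up to scale $W$} if:
\begin{enumerate}
\item[(a)] $\nu'$ and $\nu$ agree on every set of sites of diameter at most $W$;
\item[(b)] every finite pattern with positive $\nu'$-probability has positive $\nu$-probability.
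\end{enumerate}

\begin{lemma}\label{l:imitate}
Assume that $P$ is $r$-local and adapted to $a$, and let $W>0$. For each $i$ there is a partition $\tilde a_i$, with values in the $i$-th alphabet of $\tom$, such that the law of the $\tilde a_i$-name imitates the $i$-th marginal of $\tilde P$ up to scale $W$. Moreover, the coordinate of $\tilde a_i$ indexed by $p_i$ is $a_i$.
\end{lemma}

\begin{proof}
We drop the index $i$ and identify the sites of $\Delta$ with its elements. Let $B_t=\{\gamma\in\Delta\colon d(1,\gamma)\le t\}$. Take a $B_s$-colouring $\chi\colon X\to\{1,\dots,N\}$. For $x\in X$, let $(\omega_p)$ and $(\chi_p)$ be the $a$-name and the $\chi$-name of $x$. Distinct sites at distance at most $s$ have distinct colours. Call $q$ a \emph{parent} of $p$ if $d(p,q)\le s$ and $\chi_q<\chi_p$.

Given $x$, we draw labels $\tom_p$ in increasing order of colour. The label $\tom_p$ is drawn, with fresh randomness, from its conditional law under $P$ given $\omega_{pB_s}$ and the values of $\tom$ at the parents of $p$.

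The result has the conditional law of $\tom_\Delta$ given $\omega_\Delta$. Indeed, any finite set of sites is contained in a finite set closed under taking parents. Enumerate the latter by increasing colour. The earlier sites within distance $s$ of a site $p$ are then exactly its parents. So, by Lemma~\ref{l:block}(ii), each draw uses the correct conditional law given $\omega_\Delta$ and all earlier draws.

Up to translation, a draw has finitely many possible inputs. It can therefore be made using a random table $U_p$, which contains an independent sample for each input. For inputs of probability zero we use an arbitrary fixed value. The tables $U_p$ are independent of each other and of $x$. They have a common law $\lambda$, which we regard as a fully supported measure on a finite set. There is thus a map $\Phi$ such that
\[
\tom_p=\Phi\big((\omega_{p\gamma},\chi_{p\gamma},U_{p\gamma})_{\gamma\in B_{Ns}}\big)\qquad(p\in\Delta).
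\]

Apply Lemma~\ref{l:indep} to the partition $(a,\chi)$, the set $B_{W+Ns}$ and the measure $\lambda$, to get a partition $u$. Define
\[
\tilde a(x)=\Phi\big(((a,\chi,u)(\gamma^{-1}x))_{\gamma\in B_{Ns}}\big).
\]
The $\tilde a$-name has the law of $\tom$ on $B_W$, so (a) holds by invariance. Any finite pattern which has positive probability for the $(a,\chi,u)$-name also has positive probability for $(\omega,\chi,U)$, since $\lambda$ is fully supported. This gives (b). It also gives the last assertion, because the coordinate of $\tom_1$ indexed by $1$ is almost surely $\omega_1$.
\end{proof}

The last operation changes the marginals of a local process at large scales, on all cosets at once.

\begin{lemma}\label{l:reweight}
Let $P$ be an $r$-local process with marginals $\nu_i$, and let $E\subseteq V$ be finite. There is $W>0$ with the following property. If $\nu_i'$ imitates $\nu_i$ up to scale $W$ for each $i$, then there is an $(r+2c)$-local process $P'$ with marginals $\nu'_i$ which agrees with $P$ on $E$.
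\end{lemma}

\begin{proof}
Choose a convex set $\cU_0$ with $E\subseteq V_{\cU_0}$, and let $J_0$ be the union of $E$ and the gates in $\cU_0$. Take $W\ge\max(18c+2r,\diam J_0)$.

By translation, the $\nu_i$ and $\nu'_i$ define laws $\nu,\nu'$ on the labellings of every coset. For a finite subset $I$ of a coset, put $f_I=\nu'(\omega_I)/\nu(\omega_I)$, with $f_\emptyset=1$. By (a), $f_I=1$ when $\diam I\le W$. By (b), $\E[f_{I'}\mid\omega_I]=f_I$ when $I\subseteq I'$. Here and below, $\E$ refers to $P$.

Let $\cU\subseteq\cL$ be finite and nonempty. For each finite $J\subseteq V_\cU$ containing the gates in $\cU$, give the pattern $\omega_J$ the weight
\begin{equation}\label{e:weight}
P(\omega_J)\prod_{m\in\cU}f_{J\cap m}.
\end{equation}
By Lemma~\ref{l:gates}(i), these weights are compatible as $J$ increases. They define a finite measure $Q_\cU$ on the labellings of $V_\cU$. If $\cU$ is a singleton, then $Q_\cU=\nu'$.

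Suppose that $\cU$ is tight and that $\cU'\supsetneq\cU$ is finite. Take $m$ as in Lemma~\ref{l:peel}. Its gate in $\cU'$ has diameter at most $W$. If we use in \eqref{e:weight} sets $J$ for which $J\cap m$ is this gate, the factor corresponding to $m$ equals $1$. Summing over the labels of $J\cap m$, we see that $Q_{\cU'}$ projects onto $Q_{\cU'\setminus\{m\}}$. Repeating the argument, $Q_{\cU'}$ projects onto $Q_\cU$.

Since singletons are tight, all the $Q_\cU$ are probability measures. Every finite subset of $\cL$ is contained in a tight set. So there is a unique probability measure $P'$ on labellings of $V$ which projects onto $Q_\cU$ for every tight $\cU$. By uniqueness, $P'$ is $\Gamma$-invariant. Its marginals are the $\nu'_i$. It agrees with $P$ on $J_0$, where all the factors in \eqref{e:weight} equal $1$.

It remains to prove locality. Let $\cS$ be convex, $\ell\in\cS$, and let $\varphi$ be a function of the labels in $\Sec_\ell(A)$. By approximation we may assume that $\varphi$ depends on finitely many labels, and then that $A$ is finite. Lemma~\ref{l:complete} gives a finite set $\cT$ of cosets lying over $A^{2c}$ such that $\cU=\cS\cup\cT$ is tight and $\varphi$ depends only on $\omega_\cU$.

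Let $J\subseteq V_\cU$ be a finite set containing the gates in $\cU$, the sites on which $\varphi$ depends, and the sites of $\ell$ with position in $A^{2c+r}$. Put $I=J\cap V_\cS$. As $\cU$ and $\cS$ are both tight, \eqref{e:weight} describes the $P'$-laws of both $\omega_J$ and $\omega_I$. Dividing, we get
\[
\E_{P'}[\varphi\mid\omega_I]=\E\Big[\varphi\prod_{m\in\cT\setminus\cS}f_{J\cap m}\ \Big|\ \omega_I\Big]
\]
on each pattern $\omega_I$ of positive $P'$-probability. Such a pattern also has positive $P$-probability.

The integrand on the right depends only on the labels in $\Sec_\ell(A^{2c})$. By Lemma~\ref{l:gates}(ii), the right-hand side depends only on the labels in $I\cap\Sec_\ell(A^{2c+r})$. Letting $I$ increase to $V_\cS$ and using martingale convergence for $P'$, we conclude that $P'$ is $(r+2c)$-local.
\end{proof}

We can now iterate these operations.

\begin{theorem}\label{t:main}
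Let $\Gamma$ be a countable group which is hyperbolic relative to infinite subgroups $\Delta_1,\dots,\Delta_k$, and let $\sigma_i$ be a free action of $\Delta_i$ on $(X,\mu)$. There is a free action of $\Gamma$ on $(X,\mu)$ whose restriction to $\Delta_i$ is conjugate to $\sigma_i$ for every $i$.
\end{theorem}

\begin{proof}
We may assume that $\Gamma\ne\Delta_1$. Enumerate $\Gamma\setminus\Delta_1$ as $g_1,g_2,\dots$, and fix measurable sets $A_1,A_2,\dots$ which separate the points of $X$.

We construct increasingly fine partitions $a^n=(a^n_1,\dots,a^n_k)$, processes $P_n$ which are adapted to $a^n$ and $r_n$-local for some $r_n$, and finite sets $E_n$ increasing to $V$. Start with the trivial partitions and the trivial process, and with $E_0=\emptyset$. Given $a^n$, $P_n$ and $E_{n-1}$, where $n\ge1$, proceed as follows.
\begin{enumerate}
\item Choose partitions $b_i^n$ which refine $a_i^n$ and $\{A_n,X\setminus A_n\}$. Lemma~\ref{l:refine} gives a process $P_n^*$ adapted to $b^n$. We take $b^n_1$ fine enough to ensure that $P_n^*(\omega_{p_1}=\omega_{g_jp_1})<1/n$ for all $j\le n$.
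\item Apply Lemma~\ref{l:block} to $P_n^*$ with $R=6c+n$. This gives sets $D^n_p$ and a local process $\tilde P_n$. Choose a finite set $E_n$ containing $E_{n-1}$, the sets $D^n_{p_i}$, and the sites $g_jp_1$ for $j\le n$.
\item Let $W$ be given by Lemma~\ref{l:reweight} for $\tilde P_n$ and $E_n$. Lemma~\ref{l:imitate} gives partitions $a^{n+1}$ refining $b^n$, whose names imitate the marginals of $\tilde P_n$ up to scale $W$. Lemma~\ref{l:reweight} then gives a local process $P_{n+1}$, adapted to $a^{n+1}$, which agrees with $\tilde P_n$ on $E_n$.
\end{enumerate}

For all $n'>n$, the $P_{n'}$-law of the $a^{n+1}$-labels on $E_n$ is the one given by $\tilde P_n$. So the $P_n$ converge to a $\Gamma$-invariant probability measure $P_\infty$ on labellings of $V$ with values in the inverse limits of the alphabets. Under $P_\infty$, the labelling $\omega_{\Delta_i}$ is distributed as the sequence of all the $a^n_i$-names of a random point of $X$. These partitions separate points. Hence the action of $\Delta_i$ on the law of $\omega_{\Delta_i}$ is isomorphic to $\sigma_i$.

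Let $q\in D^n_{p_i}$. Under $\tilde P_n$, the $b^n$-label at $q$ is almost surely equal to the coordinate indexed by $q$ of the label at $p_i$. Both sites lie in $E_n$, so the same identity holds under $P_\infty$. Every site belongs to $D^n_{p_i}$ for all large $n$. Therefore $\omega_{p_i}$ almost surely determines the whole labelling $\omega$. The $\Delta_i$-equivariant map $\omega\mapsto\omega_{\Delta_i}$ is thus injective on a set of full measure. It follows that the restriction to $\Delta_i$ of the action of $\Gamma$ on $P_\infty$ is isomorphic to $\sigma_i$.

Finally we check freeness. Nontrivial elements of $\Delta_1$ have almost no fixed points, since $\sigma_1$ is free. If $g_j\omega=\omega$, then $\omega_{p_1}=\omega_{g_jp_1}$. This event has $P_\infty$-probability less than $1/n$ for all $n\ge j$, so it is null.
\end{proof}

\begin{remark*}
Freeness of the $\sigma_i$ is needed for the colourings in Lemmas~\ref{l:indep} and~\ref{l:imitate}, and it cannot be omitted. The free group on $x,y$ is hyperbolic relative to $\langle x\rangle$, $\langle y\rangle$ and $\langle xy\rangle$. But if the first two subgroups act trivially, so does the third.
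\end{remark*}

For quasiconvex subgroups of hyperbolic groups, the theorem leads to a complete characterization. We use the following standard facts. An element $\delta$ of infinite order in a hyperbolic group $\Lambda$ lies in a unique maximal virtually cyclic subgroup $M_\Lambda(\delta)$, which is the commensurator of $\langle\delta\rangle$. Finitely many pairwise nonconjugate subgroups of this form are an almost malnormal family of quasiconvex subgroups. We also use that Chacon's transformation is ergodic, commutes only with its powers, and is not conjugate to its inverse \cite{dJRS}.

\begin{cor}\label{c:hyp}
Let $\Delta$ be an infinite quasiconvex subgroup of a hyperbolic group $\Gamma$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Delta$ is almost malnormal in $\Gamma$;
\item[(ii)] every free action of $\Delta$ on $(X,\mu)$ extends to a free action of $\Gamma$ on $(X,\mu)$.
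\end{enumerate}
If $\Gamma$ is torsion-free and (i) fails, then some free action of $\Delta$ extends to no action of $\Gamma$ at all.
\end{cor}

\begin{proof}
Theorem~\ref{t:main} shows that (i) implies (ii). Assume that $\Delta\cap g^{-1}\Delta g$ is infinite for some $g\notin\Delta$. This intersection is quasiconvex, so it contains an element $\delta$ of infinite order. Put $\delta'=g\delta g^{-1}\in\Delta$. The group $\Delta$ is hyperbolic; let $M=M_\Delta(\delta)$ and $M'=M_\Delta(\delta')$.

Suppose first that $M$ and $M'$ are not conjugate in $\Delta$. Apply Theorem~\ref{t:main} to $\Delta$, with a Bernoulli shift of $M$ and the translation action of $M'$ on its profinite completion. We get a free action of $\Delta$ in which $\delta$ is mixing and $\delta'$ is not. It has no extension to $\Gamma$, where these two elements are conjugate.

Otherwise, after multiplying $g$ on the left by an element of $\Delta$, we may assume that $\delta'\in M$. Then $g\in\hat M=M_\Gamma(\delta)$, so $M$ is a proper subgroup of finite index in $\hat M$. Choose $t\in M$ generating an infinite cyclic normal subgroup of $\hat M$. If $\Gamma$ is torsion-free, let $t$ generate $M$. Let $t$ act by Chacon's transformation $T$, and induce this action from $\langle t\rangle$ to $M$. By Theorem~\ref{t:main}, the resulting free action of $M$ extends to a free action $\sigma$ of $\Delta$.

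The transformation $\sigma(t)$ has exactly $[M:\langle t\rangle]$ ergodic components, each isomorphic to $T$ or $T^{-1}$. In any extension of $\sigma$ to $\Gamma$, the group $\hat M$ permutes these components. Since $[\hat M:\langle t\rangle]>[M:\langle t\rangle]$, some $h\in\hat M\setminus\langle t\rangle$ preserves one of them. There, $h$ conjugates $t$ to $t^{\pm1}$, so it acts as a power of $t$. Hence the extension is not free.

If $\Gamma$ is torsion-free, then $\hat M$ is cyclic and $\sigma(t)=T$. An extension would provide an $n$-th root of $T$ for some $n\ge2$. This is impossible, since such a root commutes with $T$.
\end{proof}

\begin{cor}\label{c:elements}
Let $\Gamma$ be a torsion-free hyperbolic group. Let $\gamma_1,\dots,\gamma_k$ be nontrivial elements which are not proper powers, with $\gamma_i$ not conjugate to $\gamma_j^{\pm1}$ for $i\ne j$. For any aperiodic $T_1,\dots,T_k\in G$, there is a free action of $\Gamma$ in which each $\gamma_i$ acts as a conjugate of $T_i$.

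In particular, if $T_1,T_2,T_3$ are aperiodic, then $T_3=S_1S_2$ for some conjugates $S_1$ of $T_1$ and $S_2$ of $T_2$.
\end{cor}

\begin{proof}
The groups $\langle\gamma_i\rangle=M_\Gamma(\gamma_i)$ are pairwise nonconjugate, so Theorem~\ref{t:main} applies. For the second statement, use the elements $x$, $y$ and $xy$ of the free group on $x,y$.
\end{proof}

\begin{cor}\label{c:words}
Let $w$ be a nontrivial element of the free group $\mathbb F_n$. Write $w=v^e$, where $e\ge1$ and $v$ is not a proper power. The image of the word map $w\colon G^n\to G$ is the set of all $e$-th powers. Thus it is always comeager, and it equals $G$ if and only if $e=1$.
\end{cor}

\begin{proof}
We show that every $T\in G$ is a value of $v$. Split $X$ into the set where $T$ is aperiodic and the sets $X_j$, $j\ge1$, where it has period exactly $j$. It suffices to solve the equation on each of these pieces which has positive measure.

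On the aperiodic piece, use Corollary~\ref{c:elements}. On $X_1$, let $\mathbb F_n$ act trivially. For $j\ge2$, the element $v$ has order exactly $j$ in $\mathbb F_n/\langle\!\langle v^j\rangle\!\rangle$ by \cite{KMS}. In a free action of this quotient on $X_j$, all orbits of $v$ have size $j$. Hence $v$ acts as a conjugate of the restriction of $T$ to $X_j$, and we conjugate the action accordingly.

This identifies the image of $w$. It is comeager by King's theorem \cite{Kin}, and it omits Chacon's transformation when $e\ge2$.
\end{proof}

\begin{cor}\label{c:T}
Every infinite finitely generated group $\Delta$ embeds in a group $\Gamma$ with Kazhdan's property (T), in such a way that every free action of $\Delta$ on $(X,\mu)$ extends to a free action of $\Gamma$ on $(X,\mu)$.
\end{cor}

\begin{proof}
Let $\Lambda$ be an infinite torsion-free hyperbolic group with property (T). The free product $\Delta*\Lambda$ is hyperbolic relative to $\Delta$. Its subgroup $\Lambda$ is suitable in the sense of \cite{Osi}: it contains two noncommensurable loxodromic elements whose maximal elementary subgroups intersect trivially.

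By \cite[Theorem~2.4]{Osi}, there is a quotient $\Gamma$ of $\Delta*\Lambda$ such that $\Delta$ embeds in $\Gamma$, the group $\Gamma$ is hyperbolic relative to $\Delta$, and a given finite generating set of $\Delta$ is mapped into the image of $\Lambda$. Then $\Gamma$ is a quotient of $\Lambda$, so it has property (T). Theorem~\ref{t:main} concludes the proof.
\end{proof}

These results do not decide the extension problem for arbitrary pairs $\Delta\le\Gamma$, and our proof has two visible limitations. It handles finitely many subgroups at a time, because one geometric constant must serve for all of them. It also uses the properness of $Y$, which makes the sets $D_p$ finite while keeping the constants of Lemma~\ref{l:convex} fixed. Removing the second limitation would bring in mapping class groups, among others. We do not know whether either one is necessary.

\begin{question}
Does Theorem~\ref{t:main} hold for hyperbolically embedded subgroups? Does Corollary~\ref{c:elements} hold for infinite families, so that the conjugacy classes of all the maximal cyclic subgroups can be prescribed at once?
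\end{question}

\begin{thebibliography}{dJRS}
\bibitem[AHO]{AHO} C. Abbott, D. Hume and D. Osin, \emph{Extending group actions on metric spaces}, J. Topol. Anal. 12 (2020), 625--665.
\bibitem[AW]{AW} M. Ab\'ert and B. Weiss, \emph{Bernoulli actions are weakly contained in any free action}, Ergodic Theory Dynam. Systems 33 (2013), 323--333.
\bibitem[Age]{Age} O. N. Ageev, \emph{On extensions of typical group actions}, arXiv:1212.2660.
\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015), 1--64.
\bibitem[Bow]{Bow} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012), 1250016.
\bibitem[dJRS]{dJRS} A. del Junco, M. Rahe and L. Swanson, \emph{Chacon's automorphism has minimal self joinings}, J. Analyse Math. 37 (1980), 276--284.
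\bibitem[DM]{DM} R. Dougherty and J. Mycielski, \emph{Representations of infinite permutations by words (II)}, Proc. Amer. Math. Soc. 127 (1999), 2233--2243.
\bibitem[Hru]{Hru} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010), 1807--1856.
\bibitem[HO]{HO} M. Hull and D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013), 2635--2665.
\bibitem[KMS]{KMS} A. Karrass, W. Magnus and D. Solitar, \emph{Elements of finite order in groups with a single defining relation}, Comm. Pure Appl. Math. 13 (1960), 57--66.
\bibitem[Kec]{Kec} A. S. Kechris, \emph{Global aspects of ergodic group actions}, Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.
\bibitem[KST]{KST} A. S. Kechris, S. Solecki and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999), 1--44.
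\bibitem[Kin]{Kin} J. L. F. King, \emph{The generic transformation has roots of all orders}, Colloq. Math. 84/85 (2000), 521--547.
\bibitem[Mel]{Mel} J. Melleray, \emph{Extensions of generic measure-preserving actions}, Ann. Inst. Fourier 64 (2014), 607--623; arXiv:1201.4447.
\bibitem[Osi]{Osi} D. Osin, \emph{Small cancellations over relatively hyperbolic groups and embedding theorems}, Ann. of Math. 172 (2010), 1--39.
\bibitem[Ryz]{Ryz} V. V. Ryzhikov, \emph{Representation of transformations preserving the Lebesgue measure in the form of a product of periodic transformations}, Mat. Zametki 38 (1985), 860--865.
\bibitem[ST]{ST} J. Schneider and A. Thom, \emph{Word images in symmetric and classical groups of Lie type are dense}, Pacific J. Math. 311 (2021), 475--504.
\bibitem[TD]{TD} R. D. Tucker-Drob, \emph{Weak equivalence and non-classifiability of measure preserving actions}, Ergodic Theory Dynam. Systems 35 (2015), 293--336.
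\end{thebibliography}

\end{document}
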